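\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{P}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\supp}{supp}
\newcommand{\DISJ}{\mathrm{DISJ}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}

\begin{document}

\title[Set Disjointness with Three Parties]{Set Disjointness with Three Parties:\\ Beyond the Discrepancy Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strongest known bounded-error lower bounds for set disjointness in the
number-on-the-forehead model apply to quantum protocols too, and so cannot get
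past Grover search. We prove a bound that does, and it is tight. For three
parties who interact freely, deciding whether independent random subsets of
$\{1,\dots,n\}$ have a common element takes $\Theta(n^{1/3})$ bits for any
constant advantage, whereas $O(n^{1/6}\log n)$ qubits suffice. The bound extends
to a characterization, up to a logarithmic factor and a change in the error, for
distributions with independent bits and arbitrary marginals. The proof rests on a
general theorem that carries corruption bounds from two parties to three.
\end{abstract}

\maketitle

\section{Introduction}

In the \emph{number-on-the-forehead} model of Chandra, Furst, and
Lipton~\cite{cfl}, $k$ parties wish to evaluate a function $F(x_1,\dots,x_k)$.
Party $j$ can read every argument other than $x_j$, and the parties exchange
information by writing bits on a public blackboard. For a distribution $\mu$ on
the inputs, the \emph{distributional complexity} $D^\mu_\epsilon(F)$ is the
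smallest worst-case number of bits written by a protocol that errs with
probability at most $\epsilon$ under $\mu$. Its maximum over $\mu$ is the
randomized communication complexity of $F$.

A central problem in this model, with consequences in proof
complexity~\cite{bps}, is \emph{set disjointness} $\DISJ_{n,k}$. The arguments are
sets $x_1,\dots,x_k\subseteq[n]=\{1,\dots,n\}$, and the question is whether
$\bigcap_j x_j=\varnothing$. For two parties the problem was solved in two stages.
Babai, Frankl, and Simon~\cite{bfs} showed that independent random sets require
$\Omega(\sqrt n)$ bits. This is optimal for product
distributions~\cite{bfs,bgk,hmst}. Correlated sets were later shown to require
$\Omega(n)$ bits~\cite{ks,razborov}. At the other extreme, Podolskii and
Sherstov~\cite{ps} determined the randomized complexity for every $k\geq\log n$.

For three parties, neither stage has been completed. Beame, Pitassi, Segerlind,
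and Wigderson~\cite{bpsw} proved a bound of $\Omega(n^{1/3})$ for protocols in
which one party speaks once, at the start, and is silent afterward.
Klauck~\cite{klauck} raised this to $\Omega(\sqrt n)$. For unrestricted protocols,
the first polynomial bounds are due to Lee and Shraibman~\cite{ls} and
Chattopadhyay and Ada~\cite{ca}, and the best is Sherstov's
$\Omega(\sqrt n/2^kk)$~\cite{sherstov}. A linear bound is known for deterministic
protocols~\cite{ry}. The polynomial bounded-error results for unrestricted
protocols all come from variants of the discrepancy method~\cite{bns}, which bounds
quantum communication as well~\cite{lss}. Since quantum search solves disjointness
with a quadratic saving~\cite{bcw,aa}, this method is not suited to finding the
classical complexity, whether in the worst case or on random sets.

\subsection{Our results}

We prove the three-party counterpart of the Babai--Frankl--Simon lower bound. Let
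$\mu_n$ be the distribution under which every element of $[n]$ belongs to each of
three sets $x,y,z$ independently with probability $p$, where $(1-p^3)^n=1/2$. Then
$p=\Theta(n^{-1/3})$, and the two answers are equally likely.

\begin{thm}[Main result]\label{thm:main}
For every constant $0<\epsilon<1/2$,
\[
D^{\mu_n}_\epsilon(\DISJ_{n,3})=\Theta(n^{1/3}).
\]
A quantum protocol achieves error $\epsilon$ under $\mu_n$ with
$O(n^{1/6}\log n)$ qubits.
\end{thm}

\noindent The protocols here are unrestricted. We know of no earlier tight bound
for disjointness with constant error and a constant number $k\geq3$ of freely
interacting parties, and of none in that setting that separates classical from
quantum communication.

The lower bound does not depend on the symmetry of $\mu_n$. Let $\mu$ be any
distribution under which the $3n$ input bits are independent, and let
$\alpha_i,\beta_i,\gamma_i$ be the probabilities that $i$ belongs to $x,y,z$.
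Define $s_\mu(\delta)$ to be the least $s\geq1$ with
\[
\sum_{i:\ \max\{\alpha_i,\beta_i,\gamma_i\}<1/s}\alpha_i\beta_i\gamma_i\leq\delta .
\]
This one parameter determines the complexity.

\begin{thm}\label{thm:marginals}
Fix constants $0<\delta\leq\rho<1$. Let $n\geq2$, and let $\mu$ be a distribution
with independent bits under which $x\cap y\cap z=\varnothing$ with probability at
least $\rho$. Then
\begin{align*}
D^\mu_{2\delta}(\DISJ_{n,3})&=O(s_\mu(\delta)\log n),\\
D^\mu_{\rho\delta/4}(\DISJ_{n,3})+1&=\Omega(s_\mu(\delta)).
\end{align*}
\end{thm}

\noindent Since $s_\mu(\delta)\leq(n/\delta)^{1/3}$, the distribution $\mu_n$ is
the hardest of its kind, up to a logarithmic factor. Finally, we consider
\emph{product distributions}, under which the sets are independent of each other
but otherwise arbitrary.

\begin{thm}\label{thm:product}
Define $e_1=1$ and $1/e_k=1/e_{k-1}+1/(k-1)$. For all constants $k\geq2$ and
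$0<\epsilon<1$, all $n\geq2$, and every product distribution $\mu$,
\[
D^\mu_\epsilon(\DISJ_{n,k})=O(n^{e_k}\log n).
\]
\end{thm}

\noindent We have $e_3=2/5$ and $e_k=\Theta(1/\log k)$. For three parties, the
hardest product distribution therefore costs between $\Omega(n^{1/3})$ and
$O(n^{2/5}\log n)$ bits, which is polynomially less than the worst case.

Two larger problems remain open. We do not improve the worst-case bound
$\Omega(\sqrt n)$. Our lower bounds are also specific to three parties, and say
nothing about the barrier at $k=\log n$ discussed in~\cite{ps}.

\subsection{Our techniques}

A transcript of a three-party protocol corresponds to the set of triangles in a
tripartite graph. We prove a \emph{corruption bound}: if the triangles have measure
at least $2^{-c}$, with $c\ll n^{1/3}$, then the disjoint triples are not
overrepresented among them. The party who sees $(x,y)$ is eliminated by taking
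$q=\Theta(c)$ independent copies of $z$. For fixed copies, the other two parties
determine a rectangle in $(x,y)$, to which a two-party bound applies.

The difficulty is that this compares only the $q$th moments of two quantities: the
number of common neighbors of $x$ and $y$, and the number of those that give a
disjoint triple. The pairs that matter may have far fewer common neighbors than
the pairs that dominate the moments. We therefore pass to a box in which the number
of common neighbors is concentrated. To reach the exponent $1/3$, the box must have
measure $2^{-O(c^2)}$.

The plan follows earlier work. The concentration argument, based on nonnegative
moments, is due to Kelley and Meka~\cite{km} and, for graphs, to Kelley, Lovett,
and Meka~\cite{klm}. The closest predecessor is the paper of Wang, Wu, and
Yang~\cite{wwy}. They combine these ideas with the decomposition of Abboud et
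al.~\cite{afklm} to prove a three-party corruption bound for a problem about
unitary matrices. Their decomposition has $\exp(O(c^7))$ pieces, which is too many
for a tight result. Kelley and Lyu~\cite{kl} and Cui, Liu, and
Woodruff~\cite{clw} reach a quadratic exponent in related sifting problems.

Our proof uses no decomposition. We choose a single piece that maximizes a suitable
score. Maximality forces the two graphs that involve $z$ to be spread up to a
constant factor. It also forces \emph{every} subgraph of either one to carry a
proportional share of the protocol's advantage. We are then free to move to any
dense rectangle of one graph, and to make that graph much more regular at little
cost.

Section~\ref{sec:prelim} collects the preliminaries. Section~\ref{sec:corruption}
proves the passage from two parties to three, for an arbitrary function.
Section~\ref{sec:disj} applies it to obtain Theorem~\ref{thm:main}, and
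Section~\ref{sec:other} proves Theorems~\ref{thm:marginals} and~\ref{thm:product}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. Probability
spaces are finite, and points of measure zero are discarded. The letter $\mu$
denotes the measure on each given space and on their products, and $\mu(S\mid T)$
denotes conditional measure. Expectations over a subset are taken with respect to
the conditional measure. We put $\|\phi\|_q=(\Exp|\phi|^q)^{1/q}$ and
$\langle\phi,\phi'\rangle=\Exp\phi\phi'$. A \emph{rectangle} is a product of two
sets, and a \emph{box} is a product of three.

\subsection{Analytic preliminaries}

A bound on conditional averages yields a bound on moments.

\begin{fact}\label{fact:tail}
Let $M,\tau>0$, and let $\phi\geq0$ satisfy
$\Exp[\phi\mid S]\leq M\mu(S)^{-\tau}$ for all nonempty sets $S$. If $r\geq1$ and
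$r\tau\leq1/2$, then $\Exp\phi^r\leq2M^r$.
\end{fact}

\begin{proof}
Taking $S=\{\phi>Mt\}$ shows that $\Prob[\phi>Mt]\leq t^{-1/\tau}$. Hence
\[
\Exp\phi^r\leq M^r\left(1+\int_1^\infty rt^{r-1-1/\tau}\,dt\right)
=\frac{M^r}{1-r\tau}.\qedhere
\]
\end{proof}

The next two inequalities are from~\cite{km,klm}.

\begin{fact}\label{fact:moments}
Let $(u_x)_{x\in X}$ and $(v_y)_{y\in Y}$ be real functions on a common probability
space. Let $x,x'\in X$ and $y,y'\in Y$ be independent. For every even $q\geq2$ and
every integer $r\geq q$,
\begin{align}
\|\langle u_x,v_y\rangle\|_q^2&\leq
\|\langle u_x,u_{x'}\rangle\|_q\,\|\langle v_y,v_{y'}\rangle\|_q,\label{eq:decouple}\\
(r/q)^q\,\|\langle v_y,v_{y'}\rangle\|_q^q&\leq
\Exp(1+\langle v_y,v_{y'}\rangle)^r.\label{eq:unbalance}
\end{align}
\end{fact}

\begin{proof}
For every integer $j\geq0$,
\[
\Exp_{x,y}\langle u_x,v_y\rangle^j=\Exp_{z_1,\dots,z_j}
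\left[\Exp_x\prod_{i=1}^ju_x(z_i)\cdot\Exp_y\prod_{i=1}^jv_y(z_i)\right].
\]
The Cauchy--Schwarz inequality gives \eqref{eq:decouple}. The same identity shows
that all moments of $\langle v_y,v_{y'}\rangle$ are nonnegative. To obtain
\eqref{eq:unbalance}, expand its right-hand side, keep only the term of degree $q$,
and use $\binom rq\geq(r/q)^q$.
\end{proof}

\subsection{Probability and information}

If $V$ is a sum of independent random variables with values in $[0,b]$, the
Chernoff bound states that
\begin{equation}\label{eq:chernoff}
\Prob[V<(1-\epsilon)\Exp V]\leq\exp(-\epsilon^2\Exp V/(2b))\qquad(0<\epsilon<1).
\end{equation}
Relative entropy $\KL$ and mutual information $I$ are measured in nats. We use the
chain rules, the convexity of $\KL$, and the following standard facts~\cite{ct}.
First, $\KL(Q\|\nu)\geq\ln(1/\nu(\supp Q))$, with equality when $Q$ is $\nu$
conditioned on an event. Second, if $(x,y)\sim Q$, then
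$I(x;y)\leq\KL(Q\|\nu_1\times\nu_2)$ for all $\nu_1,\nu_2$. Third, for Bernoulli
distributions with parameters $a\leq p$,
\begin{equation}\label{eq:bernoulli}
\KL(a\|p)\geq(p-a)^2/(2p),
\end{equation}
because the second derivative in $a$ is at least $1/p$ on $(0,p)$.

\subsection{Multiparty communication}

In a protocol, the bits written so far determine who speaks next and, at the end,
the output. Shared randomness does not reduce $D^\mu_\epsilon$, since it can be
fixed to its best value. A \emph{cylinder intersection} in $X\times Y\times Z$ is a
set of the form
\[
K=\{(x,y,z):(x,y)\in F,\ (y,z)\in G,\ (x,z)\in H\}
\]
for bipartite graphs $F\subseteq X\times Y$, $G\subseteq Y\times Z$, and
$H\subseteq X\times Z$.

\begin{fact}[\cite{bns}]\label{fact:cylinders}
A deterministic three-party protocol of cost $c$ partitions the inputs into at most
$2^c$ cylinder intersections, on each of which its output is constant.
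\end{fact}

\section{Corruption: from two parties to three}\label{sec:corruption}

In this section $X,Y,Z$ are arbitrary probability spaces. For
$\cD\subseteq X\times Y\times Z$, write $\cD_z=\{(x,y):(x,y,z)\in\cD\}$. Our goal
is the following theorem.

\begin{thm}\label{thm:reduction}
Let $\cD\subseteq X\times Y\times Z$, $0\leq\theta\leq1$, $0<\delta<1$, and
$c\geq1$. Let $q\geq21c/\delta$ be an even integer, and let
$t\geq2^{45}cq/\delta^2$. Suppose there is a set $\cE\subseteq Z^q$ with
$\mu(\cE)\leq2^{-qt}$ such that
\begin{equation}\label{eq:hypothesis}
\mu(R\cap\cD_{z_1}\cap\dots\cap\cD_{z_q})\leq\theta^q\mu(R)+2^{-t}
\end{equation}
for all $(z_1,\dots,z_q)\notin\cE$ and all rectangles $R\subseteq X\times Y$. Then
every cylinder intersection $K$ satisfies
\[
\mu(K\cap\cD)\leq(\theta+\delta)\mu(K)+2^{-c}.
\]
\end{thm}

The next two subsections concern an arbitrary real function $\psi\leq1$ on
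$X\times Y\times Z$. For graphs $H\subseteq X\times Z$ and $G\subseteq Y\times Z$,
put
\[
\Psi(H,G)=\Exp[\psi(x,y,z)\one_H(x,z)\one_G(y,z)].
\]
This quantity is additive in each argument. We assume that
\begin{equation}\label{eq:start}
\Psi(H^*,G^*)>2^{-c}\quad\text{for some }H^*,G^*,
\end{equation}
where $c\geq1$.

\subsection{An extremal piece}

A \emph{piece} is a box $A\times B\times C$ together with nonempty graphs
$H\subseteq A\times C$ and $G\subseteq B\times C$. Its \emph{volume},
\emph{densities}, and \emph{value} are
\[
\nu=\mu(A\times B\times C),\quad h=\mu(H\mid A\times C),\quad
g=\mu(G\mid B\times C),\quad \Lambda=\Psi(H,G)/\nu .
\]

\begin{lem}\label{lem:extremal}
Assume \eqref{eq:start}, and let $\eta>0$. There is a piece with the following
properties.
\begin{enumerate}
\item[(i)] $hg\geq2^{-4c}$, $\nu\geq2^{-c/\eta}$, and $\Lambda\geq2^{-2c}$.
\item[(ii)] Any piece with volume $\omega\nu$ and densities $h',g'$ has value at
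most $\Lambda\,(h'g'/(hg))^{1/4}\omega^{-\eta}$.
\item[(iii)] If $H'\subseteq H$, then
$\Psi(H',G)\geq\frac14\mu(H'\mid H)\Psi(H,G)$. The same holds with the roles of $H$
and $G$ exchanged.
\item[(iv)] If $R\subseteq A\times C$ is a nonempty rectangle, then
\[
\mu(H\mid R)\leq16h\,\mu(R\mid A\times C)^{-2\eta}.
\]
The same holds for $G$, $g$, and rectangles in $B\times C$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a piece that maximizes the score $\Lambda\nu^\eta(hg)^{-1/4}$. Property (ii)
restates maximality.

By \eqref{eq:start}, the maximum score exceeds $2^{-c}$. Since $\psi\leq1$, we have
$\Lambda\leq\min\{h,g\}\leq\sqrt{hg}$. Therefore $(hg)^{1/4}\nu^\eta\geq2^{-c}$,
which gives the first two claims of (i). The third follows from
$\Lambda\geq2^{-c}(hg)^{1/4}$.

For (iii), put $\rho=\mu(H'\mid H)$. The case $\rho=1$ is clear. Otherwise, apply
(ii) to $H\setminus H'$ and $G$ in the same box:
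\[
\Psi(H\setminus H',G)\leq(1-\rho)^{1/4}\Psi(H,G)\leq(1-\rho/4)\Psi(H,G).
\]
Subtracting this from $\Psi(H,G)$ gives the claim.

For (iv), let $\sigma\geq1$ be the least constant that can replace $16$ in both
assertions. By symmetry, we may assume that it is attained for $H$, on a rectangle
$A'\times C'$ of relative measure $\omega$. Put
\[
L=\sigma\omega^{-2\eta},\qquad H'=H\cap(A'\times C'),\qquad G'=G\cap(B\times C').
\]
Then $H'$ has density $Lh$ in $A'\times C'$. Since $\mu(C'\mid C)\geq\omega$, the
definition of $\sigma$ shows that $G'$ has density at most $Lg$ in $B\times C'$.
By (iii),
\[
\Psi(H',G')=\Psi(H',G)\geq L\omega\Lambda\nu/4 .
\]
Thus $H'$ and $G'$ form a piece in $A'\times B\times C'$ with volume $\omega\nu$
and value at least $L\Lambda/4$. Now (ii) gives $L/4\leq L^{1/2}\omega^{-\eta}$,
that is, $\sigma\leq16$.
\end{proof}

\subsection{Concentration}

We next shrink the extremal piece so that the number of common neighbors of $x$ and
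$y$, normalized by their degrees, is concentrated.

\begin{lem}\label{lem:concentration}
Assume \eqref{eq:start}. Let $0<\epsilon<1$, let $q\geq2c+3$ be an even integer,
and put $r=\lceil2^{32}/\epsilon^2\rceil q$. There exist a box
$A\times B_1\times C_1$ of measure at least $2^{-24rc}$, functions
$u_x,v_y\colon C_1\to[0,\infty)$, and numbers $a(x),b(y)\geq0$, for $x\in A$ and
$y\in B_1$, with the following properties. All expectations are over this box.
\begin{enumerate}
\item[(i)] The functions $a(x)u_x$ and $b(y)v_y$ take values in $\{0,1\}$.
\item[(ii)] $\max_{x,z}u_x(z)\cdot\max_{y,z}v_y(z)\leq2^{4c+21}$.
\item[(iii)] $\Exp[\psi(x,y,z)\,a(x)u_x(z)\,b(y)v_y(z)]\geq2^{-2c-3}$.
\item[(iv)] $\|\langle u_x,v_y\rangle-1\|_q\leq\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\eta=1/(8r)$ and take the piece of Lemma~\ref{lem:extremal}.

\smallskip
\emph{Step 1: making $G$ regular.} Choose a nonempty rectangle
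$B_1\times C_1\subseteq B\times C$ that maximizes $g_1\omega^{4\eta}$, where
\[
g_1=\mu(G\mid B_1\times C_1),\qquad\omega=\mu(B_1\times C_1\mid B\times C).
\]
Comparison with $B\times C$ gives $g_1\omega^{4\eta}\geq g$, while
Lemma~\ref{lem:extremal}(iv) gives $g_1\leq16g\omega^{-2\eta}$. Therefore
\begin{equation}\label{eq:omega}
g_1\geq g,\qquad\omega^{-\eta}\leq4 .
\end{equation}
The box $A\times B_1\times C_1$ has measure
$\omega\nu\geq2^{-(c+2)/\eta}\geq2^{-24rc}$, as required. By maximality, every
nonempty rectangle $R\subseteq B_1\times C_1$ satisfies
\begin{equation}\label{eq:fine}
\mu(G\mid R)\leq g_1\,\mu(R\mid B_1\times C_1)^{-4\eta}.
\end{equation}

For $y\in B_1$, let $b(y)=\mu(G\mid\{y\}\times C_1)$. We claim that
\begin{equation}\label{eq:mindeg}
b(y)\geq(1-4\eta)g_1 .
\end{equation}
Put $m=\mu(\{y\}\mid B_1)$. If $m=1$, then $b(y)=g_1$. Otherwise, \eqref{eq:fine}
for the rectangle $(B_1\setminus\{y\})\times C_1$ gives
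\[
1-mb(y)/g_1\leq(1-m)^{1-4\eta}\leq1-(1-4\eta)m,
\]
which proves the claim. Define $v_y(z)=\one_G(y,z)/b(y)$ for $z\in C_1$.

\smallskip
\emph{Step 2: discarding low degrees in $H$.} Let $A_0$ be the set of $x\in A$ with
$\mu(H\mid\{x\}\times C_1)<2^{-20}h$. For $x\in A_0$, set $a(x)=0$ and
$u_x\equiv1$. For all other $x\in A$, set
\[
a(x)=\mu(H\mid\{x\}\times C_1),\qquad u_x(z)=\one_H(x,z)/a(x).
\]
Every $u_x$ and $v_y$ has mean $1$ on $C_1$. Property (i) is clear. Property (ii)
follows from $u_x\leq2^{20}/h$, $v_y\leq2/g$, and $hg\geq2^{-4c}$.

Let $G_1=G\cap(B_1\times C_1)$ and $H_0=H\cap(A_0\times C_1)$. By
Lemma~\ref{lem:extremal}(iii),
\[
\frac{\Psi(H,G_1)}{\omega\nu}\geq\frac{\Lambda g_1}{4g}.
\]
The density of $H_0$ in $A\times C_1$ is at most $2^{-20}h$. If $H_0$ is nonempty,
Lemma~\ref{lem:extremal}(ii) and \eqref{eq:omega} give
\[
\frac{\Psi(H_0,G_1)}{\omega\nu}\leq4\Lambda\left(\frac{2^{-20}g_1}{g}\right)^{1/4}
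\leq\frac{\Lambda g_1}{8g},
\]
and this bound is trivial if $H_0$ is empty. The expectation in (iii) equals
$(\Psi(H,G_1)-\Psi(H_0,G_1))/(\omega\nu)$, so it is at least
$\Lambda/8\geq2^{-2c-3}$.

\smallskip
\emph{Step 3: a coarse bound for $H$.} Fix $x'\in A\setminus A_0$, and let $N$ be
its neighborhood in $C_1$ under $H$. Then $\mu(N\mid C)\geq\omega2^{-4c-20}$. Put
$\phi(x)=\mu(H\mid\{x\}\times N)$. Since $2\eta(4c+20)\leq1$,
Lemma~\ref{lem:extremal}(iv) and \eqref{eq:omega} show that
\[
\Exp[\phi\mid S]=\mu(H\mid S\times N)\leq2^9h\,\mu(S\mid A)^{-2\eta}
\]
for every nonempty $S\subseteq A$. Fact~\ref{fact:tail} gives
$\|\phi\|_q\leq2^{10}h$. The inner product $\langle u_x,u_{x'}\rangle$ equals
$\phi(x)/a(x)\leq2^{20}\phi(x)/h$ if $x\notin A_0$, and equals $1$ if $x\in A_0$.
It also equals $1$ whenever $x'\in A_0$. Since
$\langle u_x-1,u_{x'}-1\rangle=\langle u_x,u_{x'}\rangle-1$, we obtain
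\begin{equation}\label{eq:coarse}
\|\langle u_x-1,u_{x'}-1\rangle\|_q\leq2^{30}+1\leq2^{31}.
\end{equation}

\smallskip
\emph{Step 4: a fine bound for $G$.} Fix $y'\in B_1$, and now let $N$ be its
neighborhood in $C_1$ under $G$. By \eqref{eq:mindeg},
$\mu(N\mid C_1)\geq2^{-4c-1}$. Put $\phi(y)=\mu(G\mid\{y\}\times N)$. By
\eqref{eq:fine},
\[
\Exp[\phi\mid S]\leq g_12^{4\eta(4c+1)}\mu(S\mid B_1)^{-4\eta}
\]
for every nonempty $S\subseteq B_1$. As $4\eta r=1/2$, Fact~\ref{fact:tail} gives
$\Exp\phi^r\leq2g_1^r2^{2c+1/2}$. We also have
$\langle v_y,v_{y'}\rangle=\phi(y)/b(y)$ and $(1-4\eta)^r\geq1/2$. Using
\eqref{eq:mindeg} and averaging over $y'$,
\[
\Exp\langle v_y,v_{y'}\rangle^r\leq2^{2c+3}\leq2^q .
\]
Inequality \eqref{eq:unbalance}, applied to the functions $v_y-1$, now gives
\begin{equation}\label{eq:finenorm}
\|\langle v_y-1,v_{y'}-1\rangle\|_q\leq2q/r .
\end{equation}

Finally, $\langle u_x,v_y\rangle-1=\langle u_x-1,v_y-1\rangle$. By
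\eqref{eq:decouple}, \eqref{eq:coarse}, and \eqref{eq:finenorm}, its $q$-norm is at
most $(2^{32}q/r)^{1/2}\leq\epsilon$. This proves (iv).
\end{proof}

\subsection{Eliminating the third party}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We may assume that $\theta+\delta\leq1$. Suppose that the conclusion fails for a
cylinder intersection with graphs $F,G^*,H^*$. Then \eqref{eq:start} holds for
\[
\psi(x,y,z)=\one_F(x,y)\,(\one_\cD(x,y,z)-\theta-\delta).
\]
Apply Lemma~\ref{lem:concentration} with $\epsilon=\delta/7$. For
$(x,y)\in A\times B_1$, put
\[
P(x,y)=\Exp_{z\in C_1}u_x(z)v_y(z),\qquad
P_\cD(x,y)=\Exp_{z\in C_1}u_x(z)v_y(z)\one_\cD(x,y,z).
\]
Abbreviate $W=2^{4c+21}$ and $\xi=2^{24rc-t}$. Since $r\leq2^{39}q/\delta^2$ and
$\log(W/\epsilon)\leq32c/\delta$, the assumption on $t$ gives
$\xi\leq(\epsilon/W)^q$.

We first bound $\|P_\cD\|_q$. Given $z_1,\dots,z_q\in C_1$, define
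$U(x)=\prod_ju_x(z_j)$ on $A$ and $V(y)=\prod_jv_y(z_j)$ on $B_1$. Then
\[
\Exp P_\cD^q=\Exp_{z_1,\dots,z_q\in C_1}\ \Exp_{(x,y)\in A\times B_1}
\left[U(x)V(y)\prod_{j=1}^q\one_\cD(x,y,z_j)\right].
\]
The function $UV$ is an integral of indicators of rectangles:
\[
U(x)V(y)=\int_0^{\max U}\!\!\int_0^{\max V}\one[U(x)>a]\,\one[V(y)>b]\,db\,da,
\]
where $\max U\cdot\max V\leq W^q$. Suppose that $(z_1,\dots,z_q)\notin\cE$. We
apply \eqref{eq:hypothesis} to each of these rectangles and divide by
$\mu(A\times B_1)\geq2^{-24rc}$. This bounds the inner expectation by
$\theta^q\Exp[UV]+W^q\xi$. The tuples in $\cE$ have probability at most $\xi^q$
within $C_1^q$, and for them the inner expectation is at most $W^q$. Altogether,
\[
\Exp P_\cD^q\leq\theta^q\Exp P^q+W^q\xi+(W\xi)^q\leq\theta^q\Exp P^q+2\epsilon^q .
\]
Lemma~\ref{lem:concentration}(iv) states that $\|P-1\|_q\leq\epsilon$. Hence
$\|P_\cD\|_q\leq\theta+3\epsilon$.

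Call a pair $(x,y)$ \emph{exceptional} if $P(x,y)<1-2\epsilon$ or
$P_\cD(x,y)>\theta+5\epsilon$. By Markov's inequality, and because
$\theta+5\epsilon\leq1$, exceptional pairs have probability at most
\[
2^{-q}+\left(\frac{\theta+3\epsilon}{\theta+5\epsilon}\right)^q
\leq2(1-2\epsilon)^q\leq2\e^{-6c}<2^{-2c-3}.
\]
The expectation in Lemma~\ref{lem:concentration}(iii) is the average over $(x,y)$
of
\[
\one_F(x,y)\,a(x)b(y)\,\bigl(P_\cD(x,y)-(\theta+\delta)P(x,y)\bigr).
\]
This expression is always at most $1$, by Lemma~\ref{lem:concentration}(i). It is
nonpositive unless $(x,y)$ is exceptional, since
$(\theta+\delta)(1-2\epsilon)\geq\theta+5\epsilon$. Its average is therefore less
than $2^{-2c-3}$, contradicting Lemma~\ref{lem:concentration}(iii).
\end{proof}

\section{Set disjointness}\label{sec:disj}

Throughout this section, the bits of $x,y,z\subseteq[n]$ are independent, with
marginals $\alpha_i,\beta_i,\gamma_i$. We let $\cD$ be the event
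$x\cap y\cap z=\varnothing$.

\subsection{Rectangles}

To verify \eqref{eq:hypothesis}, we need a two-party bound with the correct
exponent in its main term. The proof uses the chain rule in the way that is
customary for disjointness~\cite{razborov,bjks}.

\begin{lem}\label{lem:rectangles}
Suppose that $\alpha_i,\beta_i\leq1/s$ for all $i$. Let $U\subseteq[n]$,
$m=\sum_{i\in U}\alpha_i\beta_i$, and $0<\epsilon\leq1/4$. For every rectangle $R$
of pairs $(x,y)$,
\[
\Prob[(x,y)\in R,\ x\cap y\cap U=\varnothing]\leq
\e^{-(1-4\epsilon)m}\mu(R)+\e^{-\epsilon^3sm/2}.
\]
\end{lem}

\begin{proof}
Let $E$ be the event on the left, and put $L=\epsilon^3sm/2$. We may assume that
$\mu(E)>\e^{-L}$. From now on, $(x,y)$ has the distribution $Q$ obtained by
conditioning $\mu$ on $E$. Identify sets with bit strings, and define
\[
W_i=(x_{<i},y_{>i}),\qquad A_i=\Prob[x_i=1\mid W_i],\qquad B_i=\Prob[y_i=1\mid W_i].
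\]
Conditioning $\mu$ on $R$ gives a product distribution. Therefore
\[
\ln\frac{\mu(R)}{\mu(E)}\geq I(x;y)=\sum_iI(x_i;y\mid x_{<i})
\geq\sum_{i\in U}I(x_i;y_i\mid W_i).
\]
Let $i\in U$ and fix $W_i$. The outcome $x_i=y_i=1$ has probability $0$, but it has
probability $A_iB_i$ under the product of the marginals. So the mutual information
of $x_i$ and $y_i$ is at least $-\ln(1-A_iB_i)\geq A_iB_i$, and
\begin{equation}\label{eq:AB}
\ln\frac{\mu(R)}{\mu(E)}\geq\sum_{i\in U}\Exp A_iB_i .
\end{equation}

By convexity and the chain rule,
\[
\sum_i\Exp\KL(A_i\|\alpha_i)\leq
\sum_i\Exp\KL\bigl(\Prob[x_i=1\mid x_{<i},y]\,\big\|\,\alpha_i\bigr)
\leq\KL(Q\|\mu)<L .
\]
With \eqref{eq:bernoulli}, this gives
$\sum_i\alpha_i\Prob[A_i<(1-\epsilon)\alpha_i]\leq2L/\epsilon^2=\epsilon sm$. Since
$\beta_i\leq1/s$,
\[
\sum_i\alpha_i\beta_i\Prob[A_i<(1-\epsilon)\alpha_i]\leq\epsilon m .
\]
The same bound holds for the events $B_i<(1-\epsilon)\beta_i$, by the chain rule in
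the reverse order. The right-hand side of \eqref{eq:AB} is therefore at least
$(1-\epsilon)^2(1-2\epsilon)m\geq(1-4\epsilon)m$.
\end{proof}

\subsection{Lower bound}

We can now prove the corruption bound for three parties.

\begin{thm}\label{thm:corruption}
Suppose that $\alpha_i,\beta_i,\gamma_i\leq1/s$ for all $i$. Let $0<\delta<1$ and
$c=2^{-61}\delta^6s$. Then every cylinder intersection $K$ satisfies
\[
\mu(K\cap\cD)\leq(\mu(\cD)+\delta)\mu(K)+2^{1-c}.
\]
\end{thm}

\begin{proof}
Put $\lambda=\sum_i\alpha_i\beta_i\gamma_i$. The claim is trivial if $c\leq1$. It
is also trivial if $\lambda\leq\delta$, because $\mu(\cD)\geq1-\lambda$. So assume
that $c>1$ and $\lambda>\delta$. We will apply Theorem~\ref{thm:reduction} with
$\delta/2$ in place of $\delta$. Choose an even integer $q$ with
$42c/\delta\leq q\leq44c/\delta$, and set
\[
\epsilon=\delta/14,\qquad t=2^{47}cq/\delta^2,\qquad
\theta=\e^{-(1-6\epsilon)\lambda}.
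\]

For independent copies $z_1,\dots,z_q$ of $z$, let $U=z_1\cup\dots\cup z_q$ and
$m=\sum_{i\in U}\alpha_i\beta_i$. The events $i\in U$ are independent. Since
$q\leq2\epsilon s$, they have probabilities
\[
1-(1-\gamma_i)^q\geq q\gamma_i(1-q\gamma_i/2)\geq(1-\epsilon)q\gamma_i .
\]
Thus $m$ is a sum of independent terms in $[0,1/s^2]$, with
$\Exp m\geq(1-\epsilon)q\lambda$. Let $\cE$ be the event
$m<(1-2\epsilon)q\lambda$. By \eqref{eq:chernoff},
\[
\mu(\cE)\leq\exp(-\epsilon^2s^2q\lambda/4)\leq2^{-qt},
\]
where the last step uses
$\epsilon^2s^2\lambda/4\geq\delta^3s^2/784\geq44\cdot2^{47}c^2/\delta^3\geq t$.

The intersection $\cD_{z_1}\cap\dots\cap\cD_{z_q}$ is the event
$x\cap y\cap U=\varnothing$. Outside $\cE$, the two terms in
Lemma~\ref{lem:rectangles} satisfy
\[
\e^{-(1-4\epsilon)m}\leq\theta^q,\qquad
\e^{-\epsilon^3sm/2}\leq\e^{-\epsilon^3sq\lambda/4}\leq2^{-t}.
\]
Here the last step uses
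$\epsilon^3s\lambda/4\geq2^{-14}\delta^4s=2^{47}c/\delta^2$. So
\eqref{eq:hypothesis} holds, and Theorem~\ref{thm:reduction} gives
\[
\mu(K\cap\cD)\leq(\theta+\delta/2)\mu(K)+2^{-c}.
\]

It remains to compare $\theta$ with $\mu(\cD)$. Each
$w_i=\alpha_i\beta_i\gamma_i$ is at most $\epsilon$, so
$\mu(\cD)=\prod_i(1-w_i)\geq\e^{-(1+\epsilon)\lambda}$. Consequently
\[
\theta-\mu(\cD)\leq7\epsilon\lambda\e^{-\lambda/2}\leq\delta/2.\qedhere
\]
\end{proof}

Summing over transcripts turns this into a bound on communication.

\begin{thm}\label{thm:lower}
Suppose that $\alpha_i,\beta_i,\gamma_i\leq1/s$ for all $i$. Let $\epsilon\geq0$
and $\Delta>0$ satisfy $\epsilon+\Delta\leq\min\{\mu(\cD),1-\mu(\cD)\}$. Then
\[
D^\mu_\epsilon(\DISJ_{n,3})\geq2^{-73}\Delta^6s-\log(8/\Delta).
\]
In particular, $D^{\mu_n}_\epsilon(\DISJ_{n,3})=\Omega(n^{1/3})$ for every constant
$\epsilon<1/2$.
\end{thm}

\begin{proof}
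Consider a protocol with cost $\ell$ and error at most $\epsilon$. For each
cylinder intersection $K$ in the partition of Fact~\ref{fact:cylinders}, put
$d_K=\mu(K\cap\cD)-\mu(\cD)\mu(K)$. These numbers sum to zero.
Theorem~\ref{thm:corruption} with $\delta=\Delta/4$ therefore gives
\[
\sum_K|d_K|=2\sum_K\max\{d_K,0\}\leq\frac\Delta2+2^{\ell+2-c},
\qquad c=2^{-73}\Delta^6s .
\]
The inputs in $K$ on which the protocol errs have measure at least
\[
\min\{\mu(K\cap\cD),\mu(K\setminus\cD)\}\geq(\epsilon+\Delta)\mu(K)-|d_K| .
\]
Summing over $K$ shows that $\sum_K|d_K|\geq\Delta$. Hence
$2^{\ell+2-c}\geq\Delta/2$, as claimed. For $\mu_n$, take
$s=1/p=\Theta(n^{1/3})$.
\end{proof}

\subsection{Upper bound}

The matching protocols use known two-party results. The next proposition completes
the proof of Theorem~\ref{thm:main}.

\begin{prop}
For every constant $\epsilon>0$, disjointness can be solved under $\mu_n$ with
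error $\epsilon$ using $O(n^{1/3})$ bits, or using $O(n^{1/6}\log n)$ qubits.
\end{prop}

\begin{proof}
One party knows $x\cap z$ and another knows $y\cap z$. The answer depends only on
whether these two sets meet. Each has expected size $np^2$, so with probability at
least $1-\epsilon/2$, both have size at most $m=4np^2/\epsilon=O(n^{1/3})$. If not,
the parties abort. H{\aa}stad and Wigderson~\cite{hw} showed that two parties with
shared randomness can decide disjointness of sets of size at most $m$ using $O(m)$
bits, with any constant error. This gives the classical bound.

For the quantum bound, the first party runs Grover search over the elements of
$x\cap z$. Each of the $O(\sqrt m)$ queries to $y\cap z$ is made by exchanging
$O(\log n)$ qubits with the second party, as in~\cite{bcw}.
\end{proof}

\section{Other product distributions}\label{sec:other}

\subsection{Independent bits}

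\begin{proof}[Proof of Theorem~\ref{thm:marginals}]
Abbreviate $s=s_\mu(\delta)$, $w_i=\alpha_i\beta_i\gamma_i$, and
$m_i=\max\{\alpha_i,\beta_i,\gamma_i\}$.

For the lower bound, we may assume that $s>1$. Let $J=\{i:m_i\leq1/s\}$. The
minimality of $s$ implies that $\sum_{i\in J}w_i>\delta$. Hence the sets have a
common element in $J$ with probability at least $1-\e^{-\delta}\geq\delta/2$. They
have none with probability at least $\rho\geq\delta$.

Take a protocol with error at most $\rho\delta/4$. With probability at least $\rho$
there is no common element outside $J$, and conditioned on this event the error is
at most $\delta/4$. So we can fix the bits outside $J$ in a way that creates no
common element and keeps the error at most $\delta/4$. By independence, the bits in
$J$ keep their distribution. Theorem~\ref{thm:lower} with
$\epsilon=\Delta=\delta/4$ now gives the result.

For the upper bound, assign each $i$ with $m_i\geq1/s$ to a party whose unseen bit
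at $i$ has marginal $m_i$. This party lists $i$ if both visible bits are $1$, which
happens with probability $w_i/m_i\leq sw_i$. Since
$\rho\leq\prod_i(1-w_i)$, we have $\sum_iw_i\leq\ln(1/\rho)$. The parties abort if
the lists have more than $s\ln(1/\rho)/\delta$ elements in total, which has
probability at most $\delta$. Otherwise, each list is checked by a party who sees
the remaining set. An unassigned element is common to all three sets with
probability at most $\delta$, by the definition of $s$. The total error is at most
$2\delta$.
\end{proof}

\subsection{Independent sets}

For two parties, the next proof gives the $O(\sqrt n\log n)$ bound of~\cite{bfs}.

\begin{proof}[Proof of Theorem~\ref{thm:product}]
We use induction on $k$. Put $r=\lceil n^{e_k/(k-1)}\rceil$. The recurrence for
$e_k$ ensures that
\begin{equation}\label{eq:balance}
r^{k-1}=O(n^{e_k}),\qquad(n/r)^{e_{k-1}}\leq n^{e_k}.
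\end{equation}

In the first phase, every announcement depends on just one of the sets. The sets
therefore remain independent given the transcript. Call an element \emph{heavy} if,
given the current transcript, it belongs to each of $x_1,\dots,x_k$ with
probability greater than $1/r$. While the set $I$ of heavy elements has size
greater than $n/r$, the parties repeat the following round.

Party $2$ announces the least element of $x_1\cap I$, or says that there is none.
If an element $i$ is announced, party $1$ reports for each $j\geq2$ whether
$i\in x_j$. If all these answers are positive, the parties have found a common
element and stop.

A round with no announced element makes more than $n/r$ elements permanently
non-heavy, so there are at most $r$ such rounds. Every other round finds a common
element with conditional probability at least $r^{-(k-1)}$. The parties abort after
$\lceil r^{k-1}\ln(2/\epsilon)\rceil$ unsuccessful rounds of the latter kind, which
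happens with probability at most $\epsilon/2$. The first phase costs
$O(r^{k-1}\log n)$ bits.

Now suppose that $|I|\leq n/r$. Partition $[n]$ into $J_1,\dots,J_k$ so that
$I\subseteq J_1$ and every element of $J_j\setminus I$ belongs to $x_j$ with
conditional probability at most $1/r$. Then $\Exp|x_j\cap J_j|\leq2n/r$ for each
$j$. The parties abort if some $x_j\cap J_j$ has more than
$u=\lceil8kn/(\epsilon r)\rceil$ elements, which happens with probability at most
$\epsilon/4$.

It remains to decide, for each $j$, whether the sets other than $x_j$ have a common
element in $x_j\cap J_j$. If $k=2$, the party who sees $x_j$ lists $x_j\cap J_j$,
and the other party answers. Suppose that $k\geq3$. All parties other than $j$ know
$x_j$. Given $x_j$ and the first phase, they face a $(k-1)$-party instance with a
product distribution on a universe of size at most $u$. By induction, they can
solve it with error $\epsilon/(4k)$. Their protocol depends on $x_j$, so they take
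turns in a fixed cyclic order for a fixed number of rounds, and one of them
announces the result. This increases the cost by a factor $O(k)$.

In either case the second phase costs $O(u^{e_{k-1}}\log n)$ bits. The total error
is at most $\epsilon$, and by \eqref{eq:balance} the total cost is
$O(n^{e_k}\log n)$.
\end{proof}

\end{document}
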